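\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{{\mathscr L}}
\newcommand{\Haus}{{\mathscr H}}
\newcommand{\ind}{{\bf 1}}
\renewcommand{\div}{{\rm div}\,}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\err}{\mathfrak{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Flows and rough singular integrals of measures]{Lagrangian flows for vector fields with gradient given by a rough singular integral of a measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
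We prove a stability estimate for regular Lagrangian flows of vector fields in $\R^N$ whose gradient is a sum of singular integrals of finite measures. The kernels need only obey a size and a cancellation condition, and nothing is assumed on the divergence. The set where two flows can differ is controlled by the mass of the part of the measures having fewer than $N-1$ tangent directions. When this part vanishes, uniqueness, stability and compactness follow. This extends the results on flows of Bouchut--Crippa and of Nguyen, and gives a short proof of Bressan's compactness conjecture. Examples show that neither the number $N-1$ nor the growth $|x|^{-N}$ of the kernels can be relaxed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Flows of non smooth vector fields}

Let $N\geq2$ and let $b:(0,T)\times\R^N\to\R^N$ satisfy the growth condition
\begin{itemize}
\item[(R1)] $\displaystyle \frac{b}{1+|x|}\in L^1\big((0,T);L^1(\R^N)\big)+L^1\big((0,T);L^\infty(\R^N)\big)$.
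\end{itemize}
A measurable map $X:[t,T]\times\R^N\to\R^N$ is a {\em regular Lagrangian flow} of $b$ starting at time $t$ if, for a.e.~$x$, the curve $X(\cdot,x)$ is an absolutely continuous solution of
$$
\dot X(s,x)=b\big(s,X(s,x)\big),\qquad X(t,x)=x,
$$
and if $X(s,\cdot)_\#\Leb^N\leq L\Leb^N$ for all $s$. The number $L\geq1$ is the {\em compression constant}. Under (R1) this agrees, up to negligible sets, with \cite[Definition 5.2]{BC}.

Such flows were shown to be well posed by DiPerna and Lions \cite{DL} in the Sobolev case and by Ambrosio \cite{A} in the $BV$ case, under bounds on the divergence. Crippa and De Lellis \cite{CDL} gave a direct proof for $W^{1,p}$, $p>1$, by estimating the integral of $\log(1+|X-\bar X|/\delta)$ for two flows $X$ and $\bar X$. For $BV$ fields the assumption on the divergence was removed by Bianchini and Bonicatto \cite{BB}, who thereby proved Bressan's compactness conjecture \cite{Br}; see also \cite{ABRV}.

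\subsection{Gradients given by singular integrals}

Bouchut and Crippa \cite{BC} extended the method of \cite{CDL} to fields with
\begin{equation}\label{e:repr}
Db=\sum_{k=1}^mK_k*g_k .
\end{equation}
They assume that $g_k\in L^1$, that $b\in L^p_\loc$ for some $p>1$, and that the kernels have the usual cancellation and satisfy $|K|+|x||\nabla K|\leq C|x|^{-N}$. The continuity equation in a setting of this kind is studied in \cite{CNSS}.

The case of measures $g_k$ is raised in \cite[Section 1.4]{BC}. Bohun, Bouchut and Crippa \cite{BBC} allow measures in an off-diagonal block of $Db$, for a fixed splitting of the variables. Nguyen \cite{Ng} treats derivatives of $BV$ functions, for kernels $\Omega(x/|x|)|x|^{-N}$ with $\Omega\in BV(\mathbb S^{N-1})$ and for integrable divergence. He also shows that uniqueness fails for general measures. It remains to understand which measures and which kernels are allowed.

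\subsection{The main result}

We consider the following kernels.

\begin{definition}[Rough singular kernel]\label{d:ker}
A distribution $K$ is a {\em rough singular kernel with constant $A$} in either of the following cases.
\begin{itemize}
\item[(a)] $\langle K,\psi\rangle=c\,\psi(0)+\int K(x)\big(\psi(x)-\psi(0)\ind_{B_1}(x)\big)dx$, where $|c|\leq A$ and, for all $0<r<R$,
$$
\int_{r<|x|<2r}|K|\log\big(2+r^N|K|\big)\,dx\leq A,\qquad\Big|\int_{r<|x|<R}K\,dx\Big|\leq A .
$$
\item[(b)] $K$ is tempered and locally integrable away from $0$, $\|\widehat K\|_\infty\leq A$, and $\int_{|x|>2|y|}|K(x-y)-K(x)|\,dx\leq A$ for all $y$.
\end{itemize}
\end{definition}

Case (a) contains $\delta_0$, every odd measurable kernel with $|K|\leq C|x|^{-N}$, and every homogeneous kernel with $\Omega\in L\log L(\mathbb S^{N-1})$ of mean zero. In both cases $y\mapsto\langle K,\psi(\cdot+y)\rangle$ is bounded for each test function $\psi$ (see Lemma~\ref{l:ker}). Integrating it against a finite measure $g$ defines the distribution $K*g$.

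Let $\F$ be the closure, in total variation, of the space of finite $\R^N$-valued measures whose divergence is a finite measure.

\begin{definition}[Layered measure]\label{d:lay}
A finite positive measure $\mu$ is {\em layered} if there is a Borel field of unit vectors $\nu$ such that $\big(e-(e\cdot\nu)\nu\big)\mu\in\F$ for every $e\in\R^N$.
\end{definition}

By results of Alberti and Marchese \cite{AM1,AM2}, this means that the decomposability bundle of $\mu$ has dimension at least $N-1$ almost everywhere. We shall not use this description. The class contains the absolutely continuous measures, the total variations of $BV$ functions, the $(N-1)$-rectifiable measures, and their sums (Lemma~\ref{l:lay}). Our assumption on the gradient is the following.

\begin{itemize}
\item[(R2*)] There are $A>0$ and a nonnegative $\beta\in L^1(0,T)$ with the following property. For every $R>0$ there exist rough singular kernels $K_1,\dots,K_m$ with constant $A$ and a function $G\in L^1(0,T)$ such that, for a.e.~$t$, identity \eqref{e:repr} holds in $\mathcal D'(B_R)$ with matrix valued measures $g_k(t)$. The measure $\mu_t=\sum_k|g_k(t)|$ has mass at most $G(t)$, and its restriction to the complement of some Borel set $Z_t$ with $\mu_t(Z_t)\leq\beta(t)$ is layered.
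\end{itemize}

If \eqref{e:repr} holds on all of $\R^N$ with arbitrary measures, (R2*) is satisfied with $\beta=G$. We can also add a perturbation $u$ which is smooth in $L^1$ in the sense of Zygmund:
\begin{itemize}
\item[(Z)] $u\in L^1((0,T)\times\R^N)$ and, for a.e.~$t$, the norm $\|u(t,\cdot+h)+u(t,\cdot-h)-2u(t,\cdot)\|_{L^1}$ is $o(|h|)$ as $h\to0$ and is at most $G(t)|h|$, with $G\in L^1(0,T)$.
\end{itemize}
For instance, (Z) holds in $L^1((0,T);B^1_{1,q})$ for every $q<\infty$.

\begin{theorem}[Stability estimate]\label{t:main}
Let $b$ satisfy {\rm(R1)} and be the sum of a field satisfying {\rm(R2*)} and a field satisfying {\rm(Z)}. Given $r,\gamma,\eta,M_0>0$ and $L\geq1$, there exist $\lambda,C'>0$ with the following property. Let $b_1,b_2$ satisfy {\rm(R1)} with norm at most $M_0$, and let $X_1,X_2$ be regular Lagrangian flows of $b_1,b_2$ starting at the same time $t$, with compression constant $L$. Then
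\begin{multline}\label{e:main}
\Leb^N\Big(\Big\{x\in B_r:\sup_{t\leq s\leq T}|X_1(s,x)-X_2(s,x)|>\gamma\Big\}\Big)\\
\leq C_{N,A}\,L\,\|\beta\|_{L^1(0,T)}+\eta+C'\sum_{i=1,2}\|b_i-b\|_{L^1((0,T)\times B_\lambda)} .
\end{multline}
\end{theorem}

\begin{corol}[Well-posedness]\label{c:well}
Let $b$ be as in Theorem~\ref{t:main}, with $\beta=0$, and fix $t\in[0,T)$.
\begin{itemize}
\item[(i)] There is at most one regular Lagrangian flow of $b$ starting at time $t$.
\item[(ii)] Let $b_n\to b$ in $L^1_\loc([0,T]\times\R^N)$ with uniform bounds in {\rm(R1)}, and let $X_n$ be flows of $b_n$ starting at time $t$ with uniformly bounded compression. Then $b$ has a regular Lagrangian flow $X$, and $\sup_s|X_n-X|\to0$ locally in measure.
\item[(iii)] The flow exists if the negative part of $\div b$ is in $L^1((0,T);L^\infty)$.
\item[(iv)] Nonnegative weakly continuous solutions in $L^\infty((0,T);L^1\cap L^\infty)$ of $\partial_t\sigma+\div(b\sigma)=0$ are determined by their initial datum.
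\end{itemize}
\end{corol}

For $g_k\in L^1$ this removes from \cite{BC} both the smoothness of the kernels and the $L^p_\loc$ assumption. For derivatives of $BV$ functions it removes from the results on flows in \cite{Ng} both the regularity of $\Omega$ and the assumption on the divergence. For $K=\delta_0$, statement (ii) implies Bressan's compactness conjecture.

The hypotheses are sharp in the following sense.

\begin{theorem}[Optimality]\label{t:opt}
In each of the following classes there is an autonomous divergence free field which satisfies {\rm(R1)} and has two different measure preserving flows.
\begin{itemize}
\item[(i)] For any integer $0\leq d\leq N-2$: $Db=K*g+f$, where $K$ is smooth away from $0$, odd and homogeneous of degree $-N$, $f\in L^1_\loc$, and $g$ has a $C^\infty_c$ density with respect to $\Haus^d$ on a $d$-plane. For $d=0$ one can take $f=0$ and $g=\kappa\delta_0$ with any $\kappa>0$ and a fixed $K$, and the flows differ on a set of measure $c_N\kappa T$.
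\item[(ii)] For any nonincreasing $\ell:(0,\infty)\to[1,\infty)$ with $\ell(0^+)=\infty$: $Db=K*g$, where $g\in L^1$, $K$ is odd, and $|K|+|x||\nabla K|\leq\ell(|x|)|x|^{-N}$.
\item[(iii)] $\|b(\cdot+h)+b(\cdot-h)-2b\|_{L^1(\R^N)}\leq C|h|$.
\end{itemize}
\end{theorem}

Thus the theory of \cite{BC} extends to all $d$-rectifiable measures exactly when $d\geq N-1$. It extends to all odd kernels bounded by $\ell(|x|)|x|^{-N}$ exactly when $\ell$ is bounded. By (i), the linear dependence on $\beta$ in \eqref{e:main} is also optimal.

\subsection{Sketch of the proof}

We use no weak type estimate. We mollify $b$ at scale $\delta$ and measure its gradient in the local Hardy space $h^1$, a norm which appears in mixing problems in \cite{HSSS}. A kernel is a sum of atoms, one for each dyadic scale, so this norm is $O(|\log\delta|)$. As in \cite{BC}, that is exactly the rate at which the argument of \cite{CDL} stops working. For a layered measure, however, the derivatives of $b$ orthogonal to $\nu$ have norm $o(|\log\delta|)$, after localization.

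Suppose that $\nu=e_1$. Following the anisotropic arguments of \cite{A,BBC,Ng}, we compare two trajectories in cylinders which are thin in the direction $e_1$. This makes every entry of $Db$ harmless except the derivative of the first component in the direction $e_1$. To deal with this entry, we measure the normal distance between two trajectories by the {\em mass} lying between them in the cylinder. In one dimension this mass is conserved, and in our setting it is almost conserved. This step is related to the cylinders of approximate flow of \cite{BB}. Mass and distance are not comparable near vacuum, but a covering lemma shows that this situation contributes little.

\subsection{Limits of the result and possible extensions}

We do not claim that every measure which is not layered produces nonuniqueness. We do not know whether $L\log L$ can be replaced by $L^1$ in Definition~\ref{d:ker}(a); the failure of Bressan's mixing conjecture \cite{BRC} suggests caution. The constant $C'$ depends on $b$ through a modulus which is not explicit, as it does in \cite{BC} through equi-integrability. Finally, Corollary~\ref{c:well}(iv) is false for signed solutions when the divergence is singular \cite{ABRV}.

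\subsection{Plan of the paper and conventions}

Section~\ref{s:back} collects the tools, and Section~\ref{s:log} derives the logarithmic bounds on $Db$. Section~\ref{s:diff} contains the pointwise estimates and the covering lemma. The estimate on trajectories is proved in Section~\ref{s:flow}, its consequences in Section~\ref{s:cons}, and Theorem~\ref{t:opt} in Section~\ref{s:opt}.

The letter $C$ denotes constants depending only on $N$ and on the parameters shown as subscripts. We fix a radial mollifier $\rho\geq0$ in $C^\infty_c(B_1)$, and write $\psi_r=r^{-N}\psi(\cdot/r)$ and $f^r=f*\rho_r$. We also fix $\zeta\in C^\infty_c(B_1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_{1/2}$.

\section{Background material}\label{s:back}

\subsection{The local Hardy space}

For a scalar or vector valued distribution $f$ we set
$$
\M f(x)=\sup\big\{|\langle f,\psi\rangle|:\ 0<r\leq1,\ \psi\in C^\infty_c(B_r(x)),\ \|\nabla\psi\|_\infty\leq r^{-N-1}\big\}.
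$$
This function is lower semicontinuous. It is bounded by a multiple of the Hardy--Littlewood maximal function, and $|f|\leq C\M f$ for continuous $f$. Moreover $\M(f*g)\leq(\M f)*|g|$ for a finite measure $g$.

The quantity $\|f\|_{h^1}=\|\M f\|_{L^1}$ is a norm on the local Hardy space of \cite{G}. We recall three classical facts.
\begin{itemize}
\item The Hardy space $H^1$ embeds in $h^1$ \cite{G}.
\item Fourier multipliers with $|\partial^\alpha\mathsf m(\xi)|\leq C_\alpha(1+|\xi|)^{-|\alpha|}$ for all $\alpha$ are bounded on $h^1$ \cite{G}.
\item Kernels as in Definition~\ref{d:ker}(b) act boundedly on $H^1$, with norm at most $C_A$ \cite{FS}.
\end{itemize}
We also need the following estimate for functions $a$ supported in $\overline B_r$:
\begin{equation}\label{e:atom}
\int a=0,\quad\int|a|\log(2+r^N|a|)\leq A\qquad\Longrightarrow\qquad\|a\|_{h^1}\leq C_A .
\end{equation}
On $B_{2r}$ this is the $L\log L$ inequality for the maximal function \cite[I.5.2]{S}. Outside $B_{2r}$, the cancellation gives $\M a(x)\leq Cr|x|^{-N-1}\|a\|_{L^1}$.

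We measure the logarithmic growth of mollifications by the seminorms
$$
\|f\|_*=\sup_{0<\delta\leq1/2}\frac{\|f^\delta\|_{h^1}}{|\log\delta|},\qquad[f]=\limsup_{\delta\to0}\frac{\|f^\delta\|_{h^1}}{|\log\delta|}.
$$
Let $\Gamma$ be the fundamental solution of the Laplacian and let $E=\zeta\Gamma$. Then $\Delta E=\delta_0-E_0$ with $E_0\in C^\infty_c(B_1)$.

\begin{lemma}\label{l:semi}
Let $g$ be a finite measure.
\begin{itemize}
\item[(i)] If $f$ has compact support, then $\|f*g\|_*\leq\|f\|_*|g|(\R^N)$ and $[f*g]\leq[f]\,|g|(\R^N)$.
\item[(ii)] $\|g\|_*\leq C|g|(\R^N)$, and $[g]=0$ if $g\in L^1$.
\item[(iii)] For every $f$, $\|\partial_i\partial_jE*f\|_*\leq C\|f\|_*$ and $[\partial_i\partial_jE*f]\leq C[f]$.
\end{itemize}
\end{lemma}

\begin{proof}
Statement (i) follows from $\M(f^\delta*g)\leq(\M f^\delta)*|g|$. Since $\M\rho_\delta\leq C(\delta+|x|)^{-N}\ind_{B_2}$, we have $\|\delta_0\|_*\leq C$, and (i) gives the first part of (ii). The second part is clear for $g\in C^\infty_c$ and follows in general by density. Finally, the Fourier transform of $\partial_i\partial_jE$ is smooth and equals $\xi_i\xi_j|\xi|^{-2}(1-\widehat{E_0})$. It is therefore a multiplier of $h^1$, which gives (iii).
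\end{proof}

\begin{lemma}\label{l:approx}
Let $u$ be a distribution with $\|Du^r\|_{L^1(B_{R+1})}\leq c|\log r|$ for $0<r\leq1/2$. Then $u\in L^1(B_R)$ and $\|u-u^\delta\|_{L^1(B_R)}\leq Cc\,\delta|\log\delta|$ for $0<\delta\leq1/2$.
\end{lemma}

\begin{proof}
Write $\rho-\rho_{1/2}=\div\psi$ with $\psi\in C^\infty_c(B_1;\R^N)$, and put $w^{(r)}=u*\rho_r*\rho_r$. Then
$$
w^{(r)}-w^{(r/2)}=r\sum_i(\psi_i)_r*\partial_i(u^r+u^{r/2}),
$$
and this has norm at most $Cc\,r|\log r|$ in $L^1(B_R)$. Summing over $r=2^{-k}\delta$ gives the required bound for $u-w^{(\delta)}$. In addition, $\|w^{(\delta)}-u^\delta\|_{L^1(B_R)}\leq\delta\|Du^\delta\|_{L^1(B_{R+1})}$.
\end{proof}

\subsection{Rough singular kernels}

The next lemma contains all that we use about the kernels.

\begin{lemma}\label{l:ker}
A rough singular kernel $K$ is locally integrable away from $0$, and $\sup_z\|(1-\zeta)K\|_{L^1(B_1(z))}<\infty$. Moreover $\|\zeta K\|_*<\infty$ and $[\zeta K]\leq C_A$.
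\end{lemma}

\begin{proof}
The integral of $|K|$ on dyadic annuli is bounded, by definition in case (a) and by \cite[Proposition 2.12]{BC} in case (b). This gives the first statement.

In case (a), let $s_k=\int_{2^{-k}<|x|<1}K$ and $\chi_k=\ind_{B_{2^{-k}}}/\Leb^N(B_{2^{-k}})$. For $k\geq0$ set
$$
a_k=K\ind_{\{2^{-k-1}<|x|\leq2^{-k}\}}+s_k\chi_k-s_{k+1}\chi_{k+1}.
$$
Then $\int a_k=0$, and $\|a_k\|_{h^1}\leq C_A$ by \eqref{e:atom}. The series telescopes, and in the sense of distributions
$$
\zeta K=c\,\delta_0+(\zeta-1)\ind_{B_1}K+\sum_{k\geq0}a_k .
$$
The first two terms are measures of mass at most $C_A$. If $2^{-k}\leq\delta$, then $a_k^\delta$ has mean zero, is supported in $\overline B_{2\delta}$, and is bounded by $C_A2^{-k}\delta^{-N-1}$. Hence $\|a_k^\delta\|_{h^1}\leq C_A\min\{1,2^{-k}/\delta\}$ for all $k$, and summation gives $\|\zeta K\|_*\leq C_A$.

In case (b), note that $\M((\zeta K)^\delta)$ vanishes outside $B_3$, and write
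$$
(\zeta K)^\delta=K*(\rho_\delta-\rho)+K*\rho-((1-\zeta)K)^\delta .
$$
Telescoping gives $\|\rho_\delta-\rho\|_{H^1}\leq C|\log\delta|$, so the first term has $h^1$ norm at most $C_A|\log\delta|$. The second term is a fixed $L^2$ function. By Lemma~\ref{l:semi}(ii), the maximal function of the third has integral on $B_3$ which is at most a constant times $|\log\delta|$ and is $o(|\log\delta|)$.
\end{proof}

\subsection{Layered measures}

\begin{lemma}\label{l:lay}
If $\tau\in\F$ and $f\in L^1(|\tau|)$, then $f\tau\in\F$. The class of layered measures is stable under absolute continuity and under countable sums with finite mass. It contains the nonnegative $L^1$ functions, the measures $|Du|$ with $u\in BV(\R^N)$, and the finite measures which are absolutely continuous with respect to $\Haus^{N-1}$ on a countably $\Haus^{N-1}$-rectifiable set.
\end{lemma}

\begin{proof}
The first assertion follows from the product rule if $f\in C^1_c$, and by density in general. It implies stability under absolute continuity, with the same field $\nu$. A countable sum is equivalent to a sum of mutually singular restrictions of its terms, and we glue the corresponding fields $\nu$.

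For $f\in L^1$ we have $fe\,\Leb^N\in\F$ for every $e$, by density of $C^1_c$. For a scalar $u\in BV$ write $Du=\nu|Du|$. The measures $\tau^{ij}=(\partial_ju)e_i-(\partial_iu)e_j$ are divergence free, and $\sum_j\nu_j\tau^{ij}=(e_i-\nu_i\nu)|Du|$. Hence $|Du|$ is layered. Finally, up to an $\Haus^{N-1}$-null set, a rectifiable set is covered by countably many boundaries of bounded Lipschitz domains, whose indicator functions are in $BV$.
\end{proof}

\section{Logarithmic bounds for the gradient}\label{s:log}

For a unit vector $\nu$, let $D_\nu u=Du\,(I-\nu\otimes\nu)$ be the gradient along $\nu^\perp$. A {\em frame} $P$ consists of a smooth nonnegative partition of unity $\varphi_0,\dots,\varphi_n$ on $\R^N$ and of unit vectors $\nu_1,\dots,\nu_n$. Given a ball $B_R$ and $\Lambda\geq1$, we set
$$
J_\delta(u;P,\Lambda)=\frac1{|\log\delta|}\int_{B_R}\Big(\varphi_0\,\M(Du^\delta)+\Lambda\sum_{a=1}^n\varphi_a\,\M(D_{\nu_a}u^\delta)\Big)dx .
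$$

\begin{definition}\label{d:H}
A field $b\in L^1_\loc([0,T]\times\R^N)$ satisfies {\em condition {\rm(H)} on $B_R$ with defect $\beta$} if there is $c\in L^1(0,T)$ such that, for a.e.~$t$,
\begin{gather}
\int_{B_R}\M(Db^\delta(t))\,dx\leq c(t)|\log\delta|\qquad\text{for }0<\delta\leq1/2,\label{e:H1}\\
\inf_P\,\limsup_{\delta\to0}J_\delta(b(t);P,\Lambda)\leq\beta(t)\qquad\text{for every }\Lambda\geq1.\label{e:H2}
\end{gather}
\end{definition}

\begin{propos}\label{p:H}
The field $b$ of Theorem~\ref{t:main} satisfies {\rm(H)} on every ball, with defect $C_A\beta$.
\end{propos}

\begin{proof}
We fix a time and omit it from the notation.

\medskip

{\sc Step 1. The Zygmund part.} Let $u$ be as in (Z), and let $\varpi(r)$ be the supremum over $|h|\leq r$ of the norm appearing there. Since $\rho$ is even, $\|u-u^r\|_{L^1}\leq\varpi(r)$. Put $r_k=2^k\delta$, and choose $n$ with $1/2<r_n\leq1$. Then
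$$
u^\delta=\rho_\delta*(u-u^\delta)+\sum_{k=1}^n(\rho_{r_{k-1}}+\rho_{r_k})*(u^{r_{k-1}}-u^{r_k})+\rho_{r_n}*u^{r_n}.
$$
By \eqref{e:atom}, $\|\nabla\rho_r\|_{h^1}\leq C/r$. Therefore
$$
\|Du^\delta\|_{h^1}\leq C\|u\|_{L^1}+C\sum_{k=0}^n\frac{\varpi(r_k)}{r_k}.
$$
It follows that $\|Du\|_*\leq C(\|u\|_{L^1}+G)$ and $[Du]=0$. Adding $u$ thus preserves (H) and the defect, and we may assume that $b\in L^1_\loc$ satisfies (R2*).

\medskip

{\sc Step 2. Representation of $b$.} We use \eqref{e:repr} on $B_{R+4}$. Let $g_{kj}$ be the $j$-th column of $g_k$, and set
$$
\Phi_{jk}=\partial_jE*(\zeta K_k),\qquad f_j=\ind_{B_{R+4}}\sum_k\big((1-\zeta)K_k\big)*g_{kj}\in L^1 .
$$
By Lemmas~\ref{l:semi} and~\ref{l:ker}, $\|\nabla\Phi_{jk}\|_*<\infty$ and $[\nabla\Phi_{jk}]\leq C_A$. Since $\Phi_{jk}$ has compact support, Lemma~\ref{l:approx} gives $\Phi_{jk}\in L^1$.

Take $\tilde\zeta\in C^\infty_c(B_{R+3})$ equal to $1$ on $B_{R+2}$. The identity $b=E_0*b+\sum_j\partial_jE*\partial_jb$ shows that, on $B_{R+2}$,
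\begin{equation}\label{e:brepr}
b=\tilde b+\sum_{j,k}\Phi_{jk}*g_{kj},\qquad\tilde b=\tilde\zeta\,(E_0*b)+\sum_j\partial_jE*f_j .
\end{equation}
The quantities in (H) depend only on the values of $b$ in $B_{R+2}$. By Lemma~\ref{l:semi}, $[D\tilde b]=0$, and \eqref{e:H1} holds with $c$ a constant multiple of $\|b\|_{L^1(B_{R+4})}+G$. This function is integrable in time.

\medskip

{\sc Step 3. Locality.} Let $\Phi=\Phi_{jk}$ and $K=K_k$. Let $g$ be a finite measure concentrated on a compact set $S$, and let $\varphi\geq0$ be bounded and vanish near $S$. We claim that
\begin{equation}\label{e:local}
\int_{B_R}\varphi\,\M(\nabla\Phi*g^\delta)\,dx=o(|\log\delta|).
\end{equation}
Choose $s\in(0,1)$ such that $\varphi=0$ within distance $4s$ of $S$. Put $\zeta'=\zeta(\cdot/s)$ and $\widetilde\Phi=\partial_j(\zeta'\Gamma)*(\zeta'K)$. Then
$$
\Phi-\widetilde\Phi=\partial_jE*\big((\zeta-\zeta')K\big)+\partial_j\big((\zeta-\zeta')\Gamma\big)*(\zeta'K).
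$$
Here $(\zeta-\zeta')K\in L^1$, and the last term is in $C^\infty_c$. Hence $\widetilde\Phi\in L^1$ and $[\nabla(\Phi-\widetilde\Phi)]=0$, so we may replace $\Phi$ by $\widetilde\Phi$ in \eqref{e:local}.

For $\delta<s$, the function $\widetilde\Phi*g^\delta$ is supported within distance $3s$ of $S$. At points where $\varphi\neq0$, only radii $r\geq s$ then matter in the definition of $\M$. An integration by parts bounds $\M(\nabla\widetilde\Phi*g^\delta)$ at such points by $s^{-N-1}\|\widetilde\Phi*g\|_{L^1}$, which proves \eqref{e:local}.

\medskip

{\sc Step 4. Tangential derivatives.} If $\tau$ and $\div\tau$ are finite measures, then $\sum_i\partial_i\Phi*\tau_i=\Phi*\div\tau\in L^1$. By Lemma~\ref{l:semi}(i),(ii) and density,
\begin{equation}\label{e:tang}
\Big[\sum_i\partial_i\Phi*\tau_i\Big]=0\qquad\text{for every }\tau\in\F .
\end{equation}
Let $\nu$ be the field associated with the restriction of $\mu$ to $\R^N\setminus Z$. Let $g\ll\mu$ be a finite scalar measure, concentrated on a subset of $\R^N\setminus Z$ where $|\nu-\nu_a|\leq\eps$ for a constant unit vector $\nu_a$. For a unit vector $e\perp\nu_a$, Lemma~\ref{l:lay} gives $\tau=(e-(e\cdot\nu)\nu)g\in\F$, and $|eg-\tau|\leq\eps|g|$. From \eqref{e:tang} we deduce
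\begin{equation}\label{e:tang2}
[\partial_e(\Phi*g)]\leq C_A\,\eps\,|g|(\R^N).
\end{equation}

\medskip

{\sc Step 5. Choice of the frame.} Given $\eps>0$, choose unit vectors $\nu_1,\dots,\nu_n$ and disjoint compact sets $S_0\subset Z$ and $S_1,\dots,S_n\subset\R^N\setminus Z$ such that
$$
|\nu-\nu_a|\leq\eps\ \text{ on }S_a\quad(a\geq1),\qquad\mu\Big(\R^N\setminus\bigcup_{a\geq0}S_a\Big)\leq\eps .
$$
Take a partition of unity with $\varphi_a=1$ near $S_a$ for each $a\geq0$. Put $u_a=\sum_{j,k}\Phi_{jk}*(\ind_{S_a}g_{kj})$. By \eqref{e:brepr}, $b=\sum_au_a+u_*$ on $B_{R+2}$, with $[Du_*]\leq C_A\eps$. By \eqref{e:local}, in the limit $u_a$ contributes only to the term of $J_\delta$ containing $\varphi_a$. Using \eqref{e:tang2} we obtain
$$
\limsup_{\delta\to0}J_\delta(b;P,\Lambda)\leq[Du_0]+\Lambda\sum_{a\geq1}[D_{\nu_a}u_a]+\Lambda[Du_*]\leq C_A\beta+C_A\Lambda\eps(G+1).
$$
Since $\eps$ is arbitrary, \eqref{e:H2} follows.
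\end{proof}

The frame can be chosen to depend smoothly on time. From now on $\delta\to0$ along the sequence $2^{-k}$.

\begin{lemma}\label{l:time}
Assume {\rm(H)} on $B_R$ with defect $\beta$. For all $\Lambda\geq1$ and $\eps>0$ there are frames $P(t)$, with constant vectors $\nu_1,\dots,\nu_n$ and with $\varphi_a\in C^\infty([0,T]\times\R^N)$, such that
$$
\limsup_{\delta\to0}\int_0^TJ_\delta(b(t);P(t),\Lambda)\,dt\leq\|\beta\|_{L^1}+\eps .
$$
\end{lemma}

\begin{proof}
By \eqref{e:H1}, $J_\delta\leq\Lambda c(t)$. For the same reason, $J_\delta$ is continuous with respect to the vectors $\nu_a$ and to the functions $\varphi_a\in C(\overline B_R)$, uniformly in $\delta$. Hence the infimum in \eqref{e:H2} can be taken over a fixed countable family $P_1,P_2,\dots$

Let $I_l$ be the measurable set of times for which $l$ is the first index with $\limsup_\delta J_\delta(b(t);P_l,\Lambda)\leq\beta(t)+\eps/(2T)$. These sets partition almost all of $(0,T)$. For $l_0$ large there is a smooth nonnegative partition of unity $\tau_1,\dots,\tau_{l_0}$ on $[0,T]$ with
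$$
\Lambda\sum_{l\leq l_0}\int_0^T|\tau_l-\ind_{I_l}|\,c\,dt\leq\frac\eps2 .
$$
We form $P(t)$ from the products of $\tau_l(t)$ with the functions of $P_l$, adding together those with index $0$. Then $J_\delta(b(t);P(t),\Lambda)=\sum_l\tau_l(t)J_\delta(b(t);P_l,\Lambda)$, and the reverse Fatou lemma gives the result.
\end{proof}

\section{Difference quotients in thin cylinders}\label{s:diff}

In this section we fix a unit vector $\nu$, and use orthonormal coordinates $x=(x_1,x')$ in which $\nu=e_1$. We write
$$
Q(x;h,w)=\{y:|y_1-x_1|\leq h,\ |y'-x'|\leq w\}.
$$
For a smooth field $v$, and with $q=2N/(2N+1)$, we set
$$
U=\M(Dv),\qquad V=\M(D_\nu v),\qquad U^*(x)=\sup_{0<r\leq1}\Big(\fint_{B_r(x)}U^q\Big)^{1/q}.
$$
Lower semicontinuity gives $U\leq U^*$. Since $1/q>1$, the maximal theorem gives
\begin{equation}\label{e:Ustar}
\|U^*\|_{L^1(B_\lambda)}\leq C\|U\|_{L^1(B_{\lambda+1})}.
\end{equation}

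\begin{propos}\label{p:diff}
Let $0<h\leq w\leq1/100$ and $\epsilon=h/w$.
\begin{itemize}
\item[(i)] If $|x-\bar x|\leq w$, then $|v(x)-v(\bar x)|\leq C|x-\bar x|\big(U(x)+U(\bar x)\big)$.
\item[(ii)] If $\bar x\in Q(x;2h,2w)$ and $0<\kappa\leq1$, then
$$
\frac{|v(x)-v(\bar x)|}h\leq C\kappa\big(U(x)+U(\bar x)\big)+C_\kappa\min_{Q(x;h,w)}U+C_{\kappa,\epsilon}V(x).
$$
\item[(iii)] If $|\tilde x-x|\leq w$, then
$$
\frac1h\fint_{Q(x;h,w)}|v(y)-v(x)|\,dy\leq CU^*(x)+C_\epsilon V(\tilde x).
$$
\end{itemize}
\end{propos}

\begin{proof}
For $\psi\in C^\infty_c(B_1)$, the definition of $\M$ gives
\begin{equation}\label{e:point}
|f*\psi_r(y)|\leq(1+l)^{N+1}\|\nabla\psi\|_\infty\,\M f(x)\qquad\text{if }|y-x|\leq lr,\ \ (1+l)r\leq1 .
\end{equation}
We have $\partial_rv^r=-\sum_i\partial_iv*(y_i\rho)_r$. Hence, for $r\leq1/2$,
\begin{equation}\label{e:scale}
|\partial_rv^r(y)|\leq C\inf_{B_r(y)}U,\qquad|v(y)-v^r(y)|\leq CrU(y).
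\end{equation}
Statement (i) follows by comparing $v$ with $v^r$ for $r=|x-\bar x|$ and applying \eqref{e:point} to $Dv^r$.

For (ii), take $r=\kappa h$. By \eqref{e:scale}, replacing $v$ with $v^r$ produces the first term. Given $y\in Q(x;h,w)$, we join $x$ to $\bar x$ by the polygonal line through $(x_1,y')$ and $(\bar x_1,y')$. The first and last segments are orthogonal to $\nu$, have length at most $3w$, and lie within distance $4w$ of $x$. On them $|D_\nu v^r|\leq C_{\kappa,\epsilon}V(x)$ by \eqref{e:point}. The middle segment has length at most $2h$ and lies within distance $3h$ of $y$, so $|Dv^r|\leq C_\kappa U(y)$ there. We conclude by minimizing over $y$.

For (iii) we first show that
\begin{equation}\label{e:mean}
\fint_{B_{2w}(x)}|v-v^r|\leq C(rw)^{1/2}\,U^*(x)\qquad\text{for }0<r\leq w\leq1/100 .
\end{equation}
Let $0<\tau\leq r$ and $f=|\partial_\tau v^\tau|$. By \eqref{e:scale}, $f\leq CU$, and on $B_{2w}(x)$
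$$
f^q\leq C(w/\tau)^N\fint_{B_{3w}(x)}U^q\leq C(w/\tau)^N\,U^*(x)^q .
$$
Since $N(1-q)/q=1/2$, we get
$$
\fint_{B_{2w}(x)}f\leq\Big(\sup_{B_{2w}(x)}f\Big)^{1-q}\fint_{B_{2w}(x)}f^q\leq C(w/\tau)^{1/2}\,U^*(x).
$$
Integration in $\tau$ proves \eqref{e:mean}.

Now let $Q=Q(x;h,w)$, $Q_0=Q(x;h,h)$ and $r=\epsilon^3h$. The cylinder $Q$ occupies a fraction at least $\epsilon/C$ of $B_{2w}(x)$, and $(rw)^{1/2}=\epsilon h$. Thus \eqref{e:mean} gives $\fint_Q|v-v^r|\leq ChU^*(x)$.

The affine map $\Pi y=(y_1,x'+\epsilon(y'-x'))$ sends $Q$ onto $Q_0$ and moves points orthogonally to $\nu$. By \eqref{e:point}, $|v^r(y)-v^r(\Pi y)|\leq C_\epsilon hV(\tilde x)$ on $Q$. Finally,
$$
\fint_{Q_0}|v^r-v(x)|\leq\fint_{Q_0}|v^r-v^h|+\sup_{Q_0}|v^h-v(x)|\leq ChU^*(x),
$$
by \eqref{e:mean} with $h$ in place of $w$, together with \eqref{e:point} and \eqref{e:scale}. Adding the three bounds proves (iii).
\end{proof}

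The next lemma will control the term $\min U$ near vacuum. Fix $\epsilon>0$, $0<\alpha\leq1/4$, and a density $0\leq\sigma\leq L$, with $L\geq1$. Let $Q^\pm$ be the two halves $\{\pm(y_1-x_1)\geq0\}$ of $Q(x;h,h/\epsilon)$. We say that $x$ is {\em sparse at scale $h$} if one of them satisfies
$$
\int_{Q^\pm}\sigma<\alpha^{N+1}\Leb^N(Q^\pm).
$$

\begin{lemma}[Covering lemma]\label{l:cover}
Let $f\geq0$ be lower semicontinuous, and set
$$
W(x)=\sup\Big\{\min_{Q(x;h,h/\epsilon)}f:\ 0<h\leq1,\ x\text{ is sparse at scale }h\Big\},
$$
with $\sup\emptyset=0$. Then $\int W\sigma\leq CL\alpha\int f$, where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
After a linear change of variables we may assume $\epsilon=1$. Fix a positive level and let $O$ be the open set where $f$ exceeds it. Let $Y$ be the open set of points $x$ for which, at some scale $h\leq1$, we have $Q(x;h,h)\subset O$ and the sparseness inequality holds on $Q^+$. By symmetry and the layer cake formula, it suffices to show that $\int_Y\sigma\leq CL\alpha\Leb^N(O)$.

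Put $C_1=\Leb^{N-1}(\{|x'|\leq1\})/\Leb^N(B_1)$. Let $Y'$ be the open set of centres of closed balls $B\subset O$, of radius at most $1$, with $\int_B\sigma<C_1\alpha\Leb^N(B)$. By the Besicovitch covering theorem,
$$
\int_{Y'}\sigma\leq C\alpha\Leb^N(O).
$$
Let $x\in Y$, with scale $h$, and let $\alpha h\leq\tau\leq h/2$. The ball of centre $x+\tau e_1$ and radius $\alpha h$ lies in $Q^+$, and so $x+\tau e_1\in Y'$. Thus $x$ belongs to the open segment $I=\{x+\tau e_1:-\alpha h<\tau<h/2\}\subset O$, and $\Haus^1(I\setminus Y')\leq4\alpha\Haus^1(I)$.

On each line parallel to $e_1$, a compact subset of $Y$ is covered by finitely many such segments with overlap at most two. Fubini's theorem then gives $\Leb^N(Y\setminus Y')\leq8\alpha\Leb^N(O)$, and we conclude since $\sigma\leq L$.
\end{proof}

\section{The main estimate on trajectories}\label{s:flow}

We state the estimate for families of approximate trajectories, so that it applies both to flows and to superposition solutions.

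\begin{propos}[Fundamental estimate]\label{p:fund}
Let $b$ satisfy {\rm(H)} on $B_{\lambda+1}$ with defect $\beta$, and let $L\geq1$ and $\gamma,\eta>0$. There is $C'$ with the following property. Let $(\Omega,\pi)$ be a measure space, and let $X(\cdot,\omega)$ and $\bar X(\cdot,\omega)$, $\omega\in\Omega$, be measurable families of absolutely continuous curves $[t,T]\to B_\lambda$. Assume that $X(t,\cdot)=\bar X(t,\cdot)$, and that $X(s,\cdot)_\#\pi$ and $\bar X(s,\cdot)_\#\pi$ are at most $L\Leb^N$ for all $s$. Then
$$
\pi\Big(\Big\{\sup_s|X-\bar X|>\gamma\Big\}\Big)\leq CL\|\beta\|_{L^1}+\eta+C'\mathcal E,
$$
where
$$
\mathcal E=\int_t^T\!\!\int_\Omega\Big(|\dot X-b(s,X)|+|\dot{\bar X}-b(s,\bar X)|\Big)d\pi\,ds .
$$
\end{propos}

\begin{proof}
We may assume $\mathcal E<\infty$. Note that $\pi(\Omega)\leq L\Leb^N(B_\lambda)$. Let $\sigma(s,\cdot)\leq L$ be the density of $X(s,\cdot)_\#\pi$, and let $z=\bar X-X$.

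\medskip

{\sc Step 1. Parameters and regularization.} We use parameters
$$
0<\kappa\leq1,\qquad0<\alpha\leq1/4,\qquad\theta=\alpha^{N+1}/5,\qquad0<\epsilon\leq\theta/L,
$$
a frame $(\varphi_a(s,x),\nu_a)$ smooth in time, and a small $\delta$. They will be chosen in this order. We denote by $C_*$ constants depending on $N,L,\lambda,\kappa,\alpha,\epsilon$, but not on the frame or on $\delta$. Put
$$
p=\frac1{2N+4},\qquad h_1=\delta^p,\qquad h_0=\delta^{2p},
$$
and assume $4h_1/\epsilon\leq\min\{\gamma,1/100\}$. Let $\varpi_a$ be the largest oscillation of $\varphi_a(s,\cdot)$ between points of $B_{\lambda+1}$ at distance at most $4h_1/\epsilon$. Then $\varpi=\sum_a\varpi_a\to0$ as $\delta\to0$, and we assume $\varpi\leq1$.

Let $v(s)=b^\delta(s)$. Let $U,U^*$ be as in Section~\ref{s:diff}, and let $V_a=\M(D_{\nu_a}v)$. We collect the errors in
$$
\err=|\dot X-v(s,X)|+|\dot{\bar X}-v(s,\bar X)|,\qquad\mathcal R=h_0^{-N-1}\Big(\err+\int_\Omega\err\,d\pi\Big).
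$$
By \eqref{e:H1} and Lemma~\ref{l:approx},
\begin{equation}\label{e:R}
\int_t^T\!\!\int_\Omega\mathcal R\,d\pi\,ds\leq C_*\Big(h_0^{-N-1}\mathcal E+\|c\|_{L^1}\,\delta^{1/(N+2)}|\log\delta|\Big).
\end{equation}

\medskip

{\sc Step 2. The functional.} Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Fix also a smooth nondecreasing $H$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

For $a\geq1$ we use coordinates in which $\nu_a=e_1$. Given $h\in[h_0,h_1]$, let $w=h/\epsilon$, and let $|Q^+|$ be half the volume of $Q(0;h,w)$. The normalized mass between the two trajectories is
$$
\mass_h=\frac1{|Q^+|}\int\chi\Big(\frac{|y'-X'|}w\Big)\Big[H\Big(\frac{y_1-X_1}{\epsilon h}\Big)-H\Big(\frac{y_1-\bar X_1}{\epsilon h}\Big)\Big]\sigma(s,y)\,dy .
$$
The bracket has the sign of $z_1$, and its integral in $y_1$ equals $z_1$. Therefore
\begin{equation}\label{e:mbound}
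|\mass_h|\leq2^{N-1}L|z_1|/h .
\end{equation}
We define
$$
\Psi^a_h=1-\chi\Big(\frac{\mass_h}\theta\Big)\chi\Big(\frac{z_1}h\Big)\chi\Big(\frac{|z'|}w\Big)\quad(a\geq1),\qquad\Psi^0_h=1-\chi\Big(\frac{|z|}h\Big),
$$
and
$$
F_a=\int_{h_0}^{h_1}\Psi^a_h\,\frac{dh}h,\qquad F=\sum_{a\geq0}\varphi_a(s,X)\,F_a .
$$
Every $\Psi^a_h$ vanishes if $|z|\leq2^{1-N}\theta h/L$, by \eqref{e:mbound}, and equals $1$ if $|z|\geq4h/\epsilon$. This has two consequences. First, $|F_a-F_0|\leq C_*$. Second, $F=0$ at time $t$, while $F=p|\log\delta|$ whenever $|z|>\gamma$.

The mass $\mass_h$ is the integral in $\omega'\in\Omega$ of a smooth function of $X(s,\omega')$, $X(s,\omega)$ and $\bar X(s,\omega)$. It is thus absolutely continuous in $s$, and so is $F$. Hence
\begin{equation}\label{e:lower}
p|\log\delta|\;\pi\Big(\Big\{\sup_s|z|>\gamma\Big\}\Big)\leq\int_t^T\!\!\int_\Omega|\dot F|\,d\pi\,ds .
\end{equation}
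Since $\sum_a\varphi_a=1$, we have
\begin{equation}\label{e:Fdot}
\dot F=\sum_{a\geq0}\varphi_a(s,X)\,\dot F_a+\sum_{a\geq1}(F_a-F_0)\,\frac d{ds}\varphi_a(s,X).
\end{equation}
The last sum is bounded by a multiple of $1+|\dot X|$. Its integral is at most $C''(1+\mathcal E)$, where $C''$ may depend on $b$, $T$, the parameters and the frame, but not on $\delta$.

\medskip

{\sc Step 3. The derivative of the mass.} Assume that $|z_1|\leq2h$ and $|z'|\leq2w$. We differentiate $\mass_h$ along the curves and replace each velocity by the value of $v$. The function integrated against $\sigma$ has first derivatives bounded by $C_*h^{-N-1}$, so this costs at most $C_*\mathcal R$. Three terms remain.

The derivative of $\chi$ has size $C/w$, multiplies a component of $v(y)-v(X)$, and contributes only for $y\in Q(X;3h,4w)$. The derivatives of the two functions $H$ have size $C/(\epsilon h)$. They multiply the first components of $v(y)-v(X)$ and $v(y)-v(\bar X)$, and contribute only on $Q(X;\epsilon h,4w)$ and $Q(\bar X;\epsilon h,4w)$ respectively. Using $\sigma\leq L$, we find
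\begin{multline*}
|\dot\mass_h|\leq\frac{CL}w\fint_{Q(X;3h,4w)}|v-v(X)|+\frac{CL}h\fint_{Q(X;\epsilon h,4w)}|v-v(X)|\\
+\frac{CL}h\fint_{Q(\bar X;\epsilon h,4w)}|v-v(\bar X)|+C_*\mathcal R .
\end{multline*}
We apply Proposition~\ref{p:diff}(iii) to each cylinder, with $\tilde x=X$. Each term gains a factor $\epsilon$:
\begin{equation}\label{e:mdot}
|\dot\mass_h|\leq CL\epsilon\big(U^*(X)+U^*(\bar X)\big)+C_*\big(V_a(X)+\mathcal R\big).
\end{equation}

\medskip

{\sc Step 4. The derivative of $F_a$.} Let $a\geq1$. The derivative of $\Psi^a_h$ vanishes unless $|\mass_h|\leq2\theta$, $|z_1|\leq2h$ and $|z'|\leq2w$. We consider the three factors in turn.

The derivative of $\chi(\mass_h/\theta)$ contributes only if $|\mass_h|\geq\theta$. By \eqref{e:mbound} this forces $|z_1|/2\leq h\leq2^{N-1}L|z_1|/\theta$, a range whose measure for $dh/h$ is at most $CL/\theta$. By \eqref{e:mdot}, the contribution to $|\dot F_a|$ is at most
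$$
CL^2\epsilon\theta^{-2}\big(U^*(X)+U^*(\bar X)\big)+C_*\big(V_a(X)+\mathcal R\big).
$$

The derivative of $\chi(|z'|/w)$ is at most $C|\dot z|/w$, and contributes on a range of $h$ of measure at most $\log2$. By Proposition~\ref{p:diff}(ii) with $\kappa=1$, its contribution is at most
$$
C\epsilon\big(U(X)+U(\bar X)\big)+C_*\big(V_a(X)+\mathcal R\big).
$$

The derivative of $\chi(z_1/h)$ is at most $C|\dot z|/h$, and contributes only if $h\leq|z_1|\leq2h$. Say $z_1>0$. The bracket in $\mass_h$ is then nonnegative, and equals $1$ for $\epsilon h\leq y_1-X_1\leq h-\epsilon h$. Since $|\mass_h|\leq2\theta$, the upper half $Q^+$ of $Q(X;h,w)$ satisfies
$$
\int_{Q^+}\sigma\leq(2\theta+2\epsilon L)|Q^+|<\alpha^{N+1}|Q^+| .
$$
The case $z_1<0$ is symmetric. So $X$ is sparse at scale $h$. Let $W_a$ be the function given by Lemma~\ref{l:cover} for $\nu=\nu_a$ and $f=(\varphi_a+\varpi_a)U\ind_{B_{\lambda+1}}$. Then
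$$
\varphi_a(s,X)\min_{Q(X;h,w)}U\leq W_a(X).
$$
We apply Proposition~\ref{p:diff}(ii) to this third term, and add the three contributions:
\begin{multline}\label{e:Fa}
\varphi_a(s,X)|\dot F_a|\leq C\big(\kappa+L^2\epsilon\theta^{-2}\big)\varphi_a(s,X)\big(U^*(X)+U^*(\bar X)\big)\\
+C_\kappa W_a(X)+C_*\,\varphi_a(s,X)\big(V_a(X)+\mathcal R\big).
\end{multline}

For $a=0$, only the scales $|z|/2\leq h\leq|z|$ contribute. In particular $\dot F_0=0$ if $|z|>2h_1$, and Proposition~\ref{p:diff}(i) gives
\begin{equation}\label{e:F0}
\varphi_0(s,X)|\dot F_0|\leq C\varphi_0(s,X)\,U(X)+C\big(\varphi_0(s,\bar X)+\varpi\big)U(\bar X)+C\mathcal R .
\end{equation}

\medskip

{\sc Step 5. Conclusion.} We sum \eqref{e:Fa} over $a\geq1$, add \eqref{e:F0}, and integrate using the compression bounds. At each time, Lemma~\ref{l:cover} gives
$$
\sum_{a\geq1}\int_\Omega W_a(X)\,d\pi\leq CL\alpha\sum_{a\geq1}\int_{B_{\lambda+1}}(\varphi_a+\varpi_a)U\leq2CL\alpha\int_{B_{\lambda+1}}U .
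$$
The terms with $U$ and $U^*$ are bounded through \eqref{e:Ustar} and \eqref{e:H1}. Let $\Lambda\geq1$ be at least the constant $C_*$ in \eqref{e:Fa}. We insert these bounds and \eqref{e:R} into \eqref{e:lower}--\eqref{e:Fdot}, and divide by $p|\log\delta|$:
\begin{multline*}
\pi\Big(\Big\{\sup_s|z|>\gamma\Big\}\Big)\leq CL\big(\kappa+C_\kappa\alpha+L^2\epsilon\theta^{-2}+\varpi\big)\|c\|_{L^1}\\
+CL\int_0^TJ_\delta(b(s);P(s),\Lambda)\,ds+\frac{C''}{|\log\delta|}+C''h_0^{-N-1}\mathcal E .
\end{multline*}

We choose $\kappa$, then $\alpha$, then $\epsilon$, so that the first term without $\varpi$ is at most $\eta/2$. This fixes $\Lambda$. Next, Lemma~\ref{l:time} provides a frame for which the upper limit of the second term is at most $CL\|\beta\|_{L^1}+\eta/4$. Finally we fix $\delta$ so small that the first three terms add up to at most $CL\|\beta\|_{L^1}+\eta$. None of these choices depends on $t$, $\pi$ or the curves, and the proposition holds with $C'=C''h_0^{-N-1}$.
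\end{proof}

\section{Stability, uniqueness, compactness and existence}\label{s:cons}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Integrating $|b_i|/(1+|x|)$ along the flow, as in \cite[Lemma 5.5]{BC}, we get
$$
\int_{B_r}\sup_s\log\frac{1+|X_i(s,x)|}{1+|x|}\,dx\leq\big(L+\Leb^N(B_r)\big)M_0 .
$$
Hence there is $\lambda$, depending only on $N,r,\eta,L,M_0$, such that both trajectories stay in $B_\lambda$ for all $x\in B_r$ outside a set of measure $\eta/2$. Let $\Omega$ be the set of these good points and $\pi=\Leb^N$. Then $\mathcal E\leq L\sum_i\|b_i-b\|_{L^1((0,T)\times B_\lambda)}$, and \eqref{e:main} follows from Propositions~\ref{p:H} and~\ref{p:fund}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:well}]
Statement (i) is \eqref{e:main} with $b_1=b_2=b$.

For (ii), estimate \eqref{e:main} shows that $X_n$ is a Cauchy sequence for local convergence in measure, with values in $C([t,T];\R^N)$. Its limit $X$ inherits the compression bound by Fatou's lemma. Let $\Omega_n\subset B_r$ be the set where $X_n$ and $X$ stay in $B_\lambda$. For large $\lambda$, the measure of $B_r\setminus\Omega_n$ is small uniformly in $n$. For any continuous compactly supported $\tilde b$,
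\begin{multline*}
\int_t^T\!\!\int_{\Omega_n}|b_n(s,X_n)-b(s,X)|\leq L\|b_n-b\|_{L^1((0,T)\times B_\lambda)}\\
+2L\|b-\tilde b\|_{L^1((0,T)\times B_\lambda)}+\int_t^T\!\!\int_{B_r}|\tilde b(s,X_n)-\tilde b(s,X)| .
\end{multline*}
Letting $n\to\infty$ and then $\tilde b\to b$, we see that the left hand side tends to $0$. We can therefore pass to the limit in measure in the integral equation, and $X$ is a flow of $b$.

For (iii), apply (ii) to the mollified fields $b^{1/n}$. They satisfy (R1) uniformly, and their flows have compression constant $\exp\|(\div b)^-\|_{L^1(L^\infty)}$.

For (iv) we use the superposition principle \cite{AC}. Under (R1), each solution in the stated class is the family of time marginals of a finite measure on integral curves of $b$. Given two solutions with the same datum, we disintegrate the two measures with respect to the initial point and form the conditionally independent coupling $\pi$. Proposition~\ref{p:fund} applies with $\mathcal E=0$ to the restriction of $\pi$ to pairs of curves in $B_\lambda$. As $\lambda,\gamma,\eta$ are arbitrary, $\pi$ is concentrated on the diagonal, and the two solutions coincide.
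\end{proof}

\section{Optimality of the assumptions}\label{s:opt}

The examples come from a variant of the field in \cite[Section IV.2]{DL}. That field was used in \cite{Ng} to show nonuniqueness for general measures. For $n\geq2$ let
$$
\mathsf B(y)=\frac{y_1\,y}{|y|^{n+1}},\qquad y\in\R^n .
$$
In the coordinates $\varsigma=|y|^n/n$ and $\vartheta=y/|y|$, Lebesgue measure is $d\varsigma\,d\vartheta$, and the equation $\dot y=\mathsf B(y)$ reads $\dot\vartheta=0$, $\dot\varsigma=\vartheta_1$. The flux through spheres centred at $0$ vanishes, so $\div\mathsf B=0$ in $\R^n$. Also $\mathsf B\in L^1+L^\infty$.

A trajectory with $\vartheta_1<0$ reaches the origin at time $\varsigma/|\vartheta_1|$. We continue it along the ray of direction $\iota\vartheta$, where $\iota$ is either $-I$ or the reflection $y_1\mapsto-y_1$. On the union of the two rays, with $\varsigma$ as a signed coordinate, the motion is a translation. Both choices thus give measure preserving flows. Up to time $T$ they differ on the set $\{\varsigma<-T\vartheta_1\}$, up to a null set, and this set has measure $c_nT$.

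\begin{proof}[Proof of Theorem~\ref{t:opt}]
{\sc Step 1. Statement (iii), and statement (i) for $d=0$.} Take $n=N$. The field $\mathsf B$ is even, smooth away from $0$, and homogeneous of degree $1-N$. Hence $K_0=D\mathsf B$ is an odd principal value kernel, homogeneous of degree $-N$. The field $b=\kappa\mathsf B$ proves (i) for $d=0$.

The second difference of $\mathsf B$ with step $h$ has integral at most $C|h|$ on $\{|x|\leq2|h|\}$, and is bounded by $C|h|^2|x|^{-N-1}$ elsewhere. This proves (iii).

\medskip

{\sc Step 2. Statement (i) for $d\geq1$.} Let $n=N-d$ and write $x=(y,z)\in\R^n\times\R^d$. Take nonnegative $\phi,\psi\in C^\infty_c(\R^d)$ of integral $1$, with $\psi$ even. The field $b=(\phi(z)\mathsf B(y),0)$ is divergence free and satisfies (R1). Changing time by the factor $\phi(z)$ in the flows above gives two measure preserving flows of $b$. Set
$$
\Phi(y,z)=\big(\mathsf B(y)\,|y|^{-d}\psi(z/|y|),\,0\big),\qquad g=\delta_0\otimes\phi\Leb^d .
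$$
The field $\Phi$ is even, homogeneous of degree $1-N$, and smooth away from the origin. So $K=D\Phi$ is a kernel of the required type. The first $n$ components of $b-\Phi*g$ are
$$
\mathsf B(y)\int\big(\phi(z)-\phi(z-|y|\xi)\big)\psi(\xi)\,d\xi ,
$$
and the others vanish. This function is smooth outside the plane $\{y=0\}$, which has codimension at least two, and it is $O(|y|^{1-n})$ together with its gradient near that plane. It therefore belongs to $W^{1,1}_\loc$, which gives $Db=K*g+f$ with $f\in L^1_\loc$.

\medskip

{\sc Step 3. Statement (ii).} We factor the kernel $K_0$ of Step 1. Choose $r_0=1$ and $0<r_{k+1}\leq r_k/4$ with $\ell(r_k)\geq2^k$. Define $g\in L^1$ as a sum of Gaussians, by
$$
\widehat g(\xi)=\sum_{k\geq0}2^{-k}e^{-r_k^2|\xi|^2}.
$$
Let $k(s)$ be the least $k$ with $r_ks\leq1$, and let $\Theta(s)=2^{k(s)}$. Then $\widehat g(\xi)\geq e^{-1}/\Theta(|\xi|)$. We have
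$$
|\xi|^{|\alpha|}\big|\partial^\alpha e^{-r_k^2|\xi|^2}\big|\leq C_\alpha\min\{1,(r_k|\xi|)^{-1}\},
$$
and $r_k|\xi|\geq4^{k(|\xi|)-1-k}$ for $k<k(|\xi|)$. Summing over $k$ gives $|\xi|^{|\alpha|}|\partial^\alpha\widehat g|\leq C_\alpha/\Theta(|\xi|)$. The odd function $\widehat K=\widehat{K_0}/\widehat g$ therefore satisfies
$$
|\xi|^{|\alpha|}|\partial^\alpha\widehat K(\xi)|\leq C_\alpha\Theta(|\xi|),
$$
and $K*g=K_0=D\mathsf B$.

The function $\Theta$ is nondecreasing, and $\Theta(ls)\leq2l^{1/2}\Theta(s)$ for $l\geq1$. A dyadic decomposition in frequency gives, for $i=0,1$,
$$
|\nabla^iK(x)|\leq C\sum_{j\in\mathbb Z}\frac{\Theta(2^j)\,2^{j(N+i)}}{(1+2^j|x|)^{N+2}}\leq\frac{C\,\Theta(1/|x|)}{|x|^{N+i}}\leq\frac{C\,\ell(|x|)}{|x|^{N+i}} .
$$
The dyadic pieces are odd and $|x|^{1-N}\Theta(1/|x|)$ is integrable near $0$, so $K$ is the principal value of this function. Dividing $K$ and multiplying $g$ by a constant completes the proof.
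\end{proof}

\end{document}
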